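\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newcommand{\RR}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\bP}{{\bf P}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}
\title[2D Navier-Stokes equations with white noise on the plane]
{Infinite volume limit for the 2D Navier-Stokes equations driven by space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the 2D Navier-Stokes equations on the whole plane, driven by a space-time white noise, have a global solution for almost every initial velocity whose vorticity is a spatial white noise, whatever the viscosity. The solution is unique, path by path, among those with a small polynomial growth at infinity, and the dynamics preserves the enstrophy measure. This extends to infinite volume a theorem of Da Prato and Debussche for the torus. Combining Gaussian exponential moments with a localized stability estimate, written in frames that follow the flow, we show that the periodic solutions converge in every $L^p(\Omega)$ as the period grows. The speed of convergence is polynomial.
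\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Singular stochastic PDEs have mostly been studied on compact domains. On the whole space a homogeneous noise is unbounded, so the time during which a fixed point argument works on a ball tends to zero as the ball grows. This difficulty has been overcome for equations with a strong nonlinear damping \cite{MW,GH}, for linear equations \cite{HL}, and for scalar equations with a maximum principle \cite{ZZZ}. An incompressible fluid has none of these features. Moreover, its pressure couples distant regions through a kernel which only decays polynomially.

The equations studied here are
\begin{equation}\label{NS}
\partial_t u-\nu\Delta u+(u\cdot\nabla)u+\nabla\pi=\sigma\sqrt{2\nu}\,\xi,\qquad
{\rm div}\,u=0\qquad\mbox{in }(0,\infty)\times\RR^2,
\end{equation}
where $\nu,\sigma>0$ and $\xi$ is an $\RR^2$-valued space-time white noise. Formally, they preserve the enstrophy measure, under which ${\rm curl}\,u$ is $\sigma$ times a spatial white noise. The velocity is then a log-correlated distribution. Its energy per unit area diverges both at small and at large scales.

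On the torus, the study of this measure goes back to Albeverio and Cruzeiro \cite{AC}. Da Prato and Debussche \cite{DPD} constructed a global strong solution for almost every initial condition; see also \cite{AF} for uniqueness. The restriction on the initial condition was removed in \cite{ZZ,HR}, and ergodicity is studied in \cite{HZ}. All these arguments use the finiteness of the volume. On the plane, \cite{GT,CK} treat hyperviscous or regularized models with a different invariant measure, for which the velocity is a white noise. We are not aware of a previous well-posedness result for \eqref{NS} on $\RR^2$, even local in time. Note that uniqueness is not automatic for planar flows of infinite energy \cite{MNY}.

We prove the analogue on $\RR^2$ of the theorem of Da Prato and Debussche, for all $\nu$ and $\sigma$. Let the initial vorticity be $\sigma$ times a white noise. Then the $L$-periodic solutions converge as $L\to\infty$, in every $L^p(\Omega)$, at a speed $L^{-\beta}$ with $\beta>0$ (Theorem \ref{th_conv}). The limit is a global solution of \eqref{NS}. Outside a single null set, it is the only solution whose nonlinear part grows at most like $|x|^{1/100}$ (Theorem \ref{th_wp}). Finally, the enstrophy measure, with Lebesgue measure on the additive constant in the velocity, is invariant (Theorem \ref{th_inv}). As in \cite{DPD}, the initial condition is drawn from the invariant measure. We do not treat arbitrary initial conditions, such as $u(0)=0$.

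The strategy comes from numerical analysis. Error estimates localized on a large subset of $\Omega$ were introduced by Printems \cite{Pri}, and used for fluids in \cite{CP}; see also \cite{BP}. Bessaih and Millet \cite{BM} showed how to turn them into polynomial strong rates. On the set where some random quantity is at most $M$, Gronwall's lemma multiplies the consistency error by $e^{CM}$. The complement has probability $e^{-cM}$, and $M$ is taken logarithmic in the mesh. This gives a polynomial rate only if the Gronwall exponent is linear in a quantity with exponential moments (the case $a=1$ of \cite[Theorem 6.1]{BM}).

Here the size of the box plays the role of the mesh. Because of the pressure, the consistency error on a ball of radius $R$ is only a negative power of $R$, so we can afford a Gronwall rate of order $\log R$. But the velocity reaches size $\log R$ on this ball, and a direct estimate gives a rate of at least $(\log R)^2$. We therefore estimate the error at each point in its own frame, which moves with the velocity averaged at scale $(\log R)^{-1/2}$. Only increments of the velocity remain. They are scale invariant and have Gaussian tails, which brings the rate down to $C\log R$. Using the same estimate at a second scale removes any logarithmic assumption on the competing solution.

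Two further ideas are borrowed. Recentering along a mollified flow appears in \cite{CV}. Iterating a short time estimate on balls of radii $R,R^{1/2},R^{1/4},\dots$ is close to the arguments of Bourgain \cite{Bou} and of Bringmann and Staffilani \cite{BS} for one-dimensional Schr\"odinger equations in infinite volume.

Section \ref{s2} introduces the spaces and the notion of solution. Section \ref{s3} describes the periodic approximation and bounds its moments. The localized estimates, which are deterministic, are proved in Section \ref{s4}. They give convergence in probability in Section \ref{s5}, and the main theorems in Section \ref{s6}. The Gaussian estimates are proved in the Appendix. The value of the constant $C$ may differ between occurrences.

\section{Notations and preliminary results}\label{s2}

If $u$ solves \eqref{NS} with $\nu=\sigma=1$, then $\sigma u(\sigma^2t/\nu,\sigma x/\nu)$ solves it with parameters $\nu,\sigma$ and a rescaled noise. Hence we take $\nu=\sigma=1$.

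Let $B_r=\{|x|\le r\}$ and $\la x\ra=(1+|x|^2)^{1/2}$, and let $(f,\varphi)$ denote the distributional pairing. Fix a smooth radial function $\chi$, supported in $B_1$, with integral $1$. Let $\cT$ be the set of functions supported in $B_1$ with $C^1$ norm at most $1$, and set $\varphi^r_x=r^{-2}\varphi((\cdot-x)/r)$. We use the local norms of $C^{1/4}$ and $C^{-1/8}$:
\begin{align*}
|f|_+&=\sup_{B_1}|f|+\sup_{x\ne y\in B_1}\frac{|f(x)-f(y)|}{|x-y|^{1/4}},\\
|f|_-&=\sup\big\{r^{1/8}|(f,\varphi^r_x)|:\ \varphi\in\cT,\ x\in B_1,\ 0<r\le1\big\}.
\end{align*}
For $z\in\RR^2$ and $N\ge1$, set $f^{z,N}=f(z+\cdot/N)$ and $f^z=f^{z,1}$. For $a\geq0$, let
\[
\|f\|_{\pm,a}=\sup_{z\in\RR^2}\la z\ra^{-a}|f^z|_\pm,\qquad
\|F\|_{T,a}=\Big(\int_0^T\|F(t)\|_{-,a}^4\,dt\Big)^{1/4}.
\]
The localization will bear on the seminorm
\begin{equation}\label{osc}
[f]_{z,N}=\big\|f^{z,N}-(f^{z,N},\chi)\big\|_{-,1/4},
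\end{equation}
which vanishes on constants. The definitions give $\|f\|_{-,a}\le C\|f\|_{+,a}$ and
\begin{gather}
|f^{z,N}|_+\le|f^z|_+\le CN^{1/4}\sup_{|y-z|\le1}|f^{y,N}|_+,\label{scale+}\\
\|f^{z,N}\|_{-,a}\le CN^{1/8}\la z\ra^a\|f\|_{-,a},\qquad
[f]_{z,N}\le C\|f^{z,N}\|_{-,1/4}.\label{scale-}
\end{gather}

We identify $\RR^2$ with ${\mathbb C}$, so that products of vectors are complex products. The traceless part of $u\otimes u$ is ${\bf M}(u^2)$, where
\[
{\bf M}(F)=\frac12\begin{pmatrix}{\rm Re}\,F&{\rm Im}\,F\\ {\rm Im}\,F&-{\rm Re}\,F\end{pmatrix}.
\]
Let $\bP$ be the Leray projection and $\cB F=\bP\,{\rm div}\,{\bf M}(F)$. Then $\bP[(u\cdot\nabla)u]=\cB(u^2)$ for smooth divergence-free $u$.

For a Schwartz field $\psi$, the function $\nabla\bP\psi$ and its derivatives are $O(\la x\ra^{-3})$. Hence the formula $(\cB F,\psi)=-({\bf M}(F),\nabla\bP\psi)$ defines $\cB F$ as soon as $\|F\|_{-,a}<\infty$ for some $a<1$. The field $\cB F$ is divergence free, and it vanishes if $F$ is constant. For periodic $F$, it agrees with the usual expression on the torus.

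\begin{lemma}\label{lem_spaces}
Let $0\le a<1$ and $b\ge0$.

(i) There is an absolute constant $C$ such that
\[
|fg|_-\le C\sup_{|z|\le C}|f^z|_-\,\sup_{|z|\le C}|g^z|_+ .
\]
Hence $\|fg\|_{-,a+b}\le C(a,b)\|f\|_{-,a}\|g\|_{+,b}$.

(ii) For $0<t\le T$,
\[
\|e^{t\Delta}f\|_{+,a}\le C(a,T)\|f\|_{+,a},\qquad
\|e^{t\Delta}\cB F\|_{+,a}\le C(a,T)\,t^{-11/16}\|F\|_{-,a}.
\]
Therefore, by H\"older's inequality,
\begin{equation}\label{duh}
\sup_{t\le T}\Big\|\int_0^te^{(t-s)\Delta}\cB F(s)\,ds\Big\|_{+,a}\le C(a,T)\|F\|_{T,a}.
\end{equation}

(iii) If ${\rm div}\,w=0$, $\|w\|_{-,a}<\infty$ and $c\in\RR^2$, then $\cB(2cw)=(c\cdot\nabla)w$.
\end{lemma}

\begin{proof}
(i) After a cutoff, this is the continuity of the product from $C^{-s}\times C^{s'}$ to $C^{-s}$ for $0<s<s'$; see \cite[Chapter 2]{BCD}.

(ii) To estimate $e^{t\Delta}\cB F$ near $z$, split $F$ by a smooth partition of unity at unit scale. For the pieces near $z$, we use that $\cB$ maps $C^{-1/8}$ to $C^{-9/8}$, and that $e^{t\Delta}$ maps $C^{-9/8}$ to $C^{1/4}$ with norm $Ct^{-11/16}$. For the other pieces, we use that the kernel of $e^{t\Delta}\cB$ and its derivatives are $O(|x|^{-3})$ for $|x|\ge1$, uniformly in $t\le T$. We conclude since $\sum_{k\in{\mathbb Z}^2}\la k\ra^{a-3}<\infty$. The first bound is proved in the same way.

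(iii) Write $\bP\psi=\psi-\nabla q$. Then
\[
(\cB(2cw),\psi)=-(w,(c\cdot\nabla)\psi)+\big(w,\nabla(c\cdot\nabla q-c\cdot\bP\psi)\big).
\]
The function $c\cdot\nabla q-c\cdot\bP\psi$ is $O(\la x\ra^{-2})$, and its derivatives are $O(\la x\ra^{-3})$. A cutoff argument and ${\rm div}\,w=0$ show that the last term vanishes.
\end{proof}

For a random variable $Z$, we write $Z\preceq b$ if $\|Z\|_{L^q(\Omega)}\le Cb$ for every finite $q$. Here $C$ may depend on $q$, on $T$, on the weight exponents and on the vector $c$ below, but not on $L$, $z$ or $t$. Bounding a supremum by an $\ell^q$ sum over a lattice, with $(a-a')q>2$, we obtain
\begin{equation}\label{lattice}
|f^z|_\pm\preceq b(z)\ \mbox{ for all }z\quad\Longrightarrow\quad
\|f\|_{\pm,a}\preceq\sup_z\la z\ra^{-a'}b(z)\ \mbox{ for }0\le a'<a.
\end{equation}
The same holds with a supremum over $t\le T$ in front of both norms.

Let $(\Omega,{\mathcal F},({\mathcal F}_t),\PP)$ carry a cylindrical Wiener process $W$ on $L^2(\RR^2;\RR^2)$ and an ${\mathcal F}_0$-measurable white noise $\zeta$ on $\RR^2$. Let $u_0$ be the divergence-free Gaussian field with ${\rm curl}\,u_0=\zeta$ and $(u_0,\chi)=0$, defined by
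\[
(u_0,\psi)=-\Big(\zeta,\Delta^{-1}{\rm curl}\Big(\psi-\chi\int\psi\Big)\Big).
\]
Fix $c\in\RR^2$. The initial condition is $u_0+c$, and the solution of the linear equation is
\[
X(t)=e^{t\Delta}(u_0+c)+\sqrt2\int_0^te^{(t-s)\Delta}\bP\,dW(s).
\]
The square of a random field $f$ always means the limit in probability of $(\chi^r_0*f)^2$ as $r\to0$, in the sense of distributions. Proposition \ref{prop_mom} shows that $X^2$ exists. From now on,
\[
\delta=\tfrac1{100}.
\]

\begin{defn}\label{def_sol}
Fix a realization of $(X,X^2)$, and let $\|F\|_{T,3/4}<\infty$. A remainder on $[0,T]$ with residual $F$ is a continuous function $v$ on $[0,T]\times\RR^2$ such that $\sup_{t\le T}\|v(t)\|_{+,\delta}<\infty$ and
\begin{equation}\label{mild}
v(t)=-\int_0^te^{(t-s)\Delta}\cB\big(X^2+2Xv+v^2+F\big)(s)\,ds,\qquad t\le T.
\end{equation}
A solution of \eqref{NS} on $[0,T]$ is a field $u=X+v$, where $v$ is a remainder with residual $0$.
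\end{defn}

This is the notion of solution of \cite{DPD}, with weights. The product is continuous from $C^{-1/6}\times C^{1/5}$ to $C^{-1/6}$, so mollification shows that $X^2+2Xv+v^2$ is the square of $u$. Thus \eqref{mild} with $F=0$ says that $du=(\Delta u-\cB(u^2))dt+\sqrt2\,\bP dW$ and $u(0)=u_0+c$.

\section{Periodic approximation}\label{s3}

Let $L\ge L_0$, where $L_0$ is a large absolute constant, and let $Q_L=(-L/2,L/2)^2$. Denote by $\zeta_L$ and $W_L$ the periodic extensions of the restrictions of $\zeta$ and $W$ to $Q_L$. Let $\bP_L$ be the projection on periodic divergence-free fields with mean zero. Let $g_L$ be the field of this type whose curl is $\zeta_L$ minus its mean. Its law $\mu_L$ is the enstrophy measure of the torus. Set
\begin{gather*}
m_L=c-(g_L,\chi),\qquad
X_L(t)=e^{t\Delta}(g_L+m_L)+\sqrt2\int_0^te^{(t-s)\Delta}\bP_L\,dW_L(s),\\
Y_L=X_L-X.
\end{gather*}
Note that $X_L-m_L$ is a stationary Ornstein-Uhlenbeck process with marginal $\mu_L$. The next lemma is proved in the Appendix.

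\begin{lemma}\label{lem_gauss}
Let $g$ have law $\mu_L$.

(i) The limit $g^2$ exists in $L^2(\Omega;H^{-2}_{per})$, and $|g^z|_-+|(g^2)^z|_-\preceq\log L$.

(ii) There are absolute constants $\alpha_0>0$ and $C$ such that, for $N,R\ge1$,
\begin{equation}\label{expmom}
\EE\exp\Big(\alpha_0\sup_{|z|\le R}[g]_{z,N}^2\Big)\le C(NR)^2.
\end{equation}

(iii) We have $|m_L|\preceq(\log L)^{1/2}$ and $\sup_{t\le T}|X_L(t)^z|_-\preceq\log L$.

(iv) For $|z|\le L/5$, we have $\sup_{t\le T}|Y_L(t)^z|_+\preceq\la z\ra/L$.
\end{lemma}

We use the following form of the result on the torus.

\begin{theorem}[\cite{DPD}; see also \cite{AF}]\label{th_DPD}
Let $g$ have law $\mu_L$, and let $W^\circ$ be an independent periodic cylindrical Wiener process. There is an adapted continuous process $u^\circ$ with values in periodic distributions, which is a measurable function of $(g,W^\circ)$, such that $u^\circ(0)=g$, $u^\circ(t)$ has law $\mu_L$ for every $t\geq0$, and
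\[
du^\circ=\big(\Delta u^\circ-\cB((u^\circ)^2)\big)dt+\sqrt2\,\bP_L\,dW^\circ .
\]
\end{theorem}

In \cite{DPD} the nonlinear term is defined by Fourier truncation. Each of its Fourier coefficients belongs to the second Wiener chaos and does not depend on the regularization.

We apply this theorem with $g=g_L$ and $dW^\circ(t,x)=dW_L(t,x+m_Lt)$. Since $m_L$ is ${\mathcal F}_0$-measurable, $W^\circ$ is a cylindrical Wiener process independent of ${\mathcal F}_0$. Denote the resulting process by $u_L^\circ$, and set
\begin{equation}\label{boost}
u_L(t,x)=m_L+u_L^\circ(t,x-m_Lt),\qquad v_L=u_L-X_L.
\end{equation}
By Lemma \ref{lem_spaces}(iii), $u_L$ is the periodic solution driven by $W_L$ with initial condition $g_L+m_L$. Therefore
\begin{equation}\label{vL}
v_L(t)=-\int_0^te^{(t-s)\Delta}\cB(u_L^2)(s)\,ds.
\end{equation}

\begin{prop}\label{prop_mom}
The square $X^2$ exists, and $v_L$ is a remainder with residual $F_L=X_L^2-X^2+2Y_Lv_L$. For $0<a'<a<1$,
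\begin{gather}
\sup_{t\le T}\|X(t)\|_{-,a}+\|X^2\|_{T,a}\preceq1,\qquad
\sup_{t\le T}\|Y_L(t)\|_{-,a}\preceq L^{-a'},\label{momX}\\
\sup_{t\le T}\|v_L(t)\|_{+,a}\preceq(\log L)^2,\qquad
\|F_L\|_{T,3/4}\preceq L^{-1/6}.\label{momv}
\end{gather}
\end{prop}

\begin{proof}
By Lemma \ref{lem_gauss}, $|X_L^2(t)^z|_-\preceq(\log L)^2$. On $B_{L/5}$, the field $Y_L$ is a H\"older function. Hence $X^2$ exists there, and $X_L^2-X^2=2X_LY_L-Y_L^2$. Lemma \ref{lem_spaces}(i) yields
\begin{equation}\label{sqdiff}
|(X_L^2-X^2)(t)^z|_-\preceq\la z\ra L^{-1}\log L\qquad\mbox{for }|z|\le L/8.
\end{equation}
Choosing $L=\max(L_0,8|z|)$, we deduce
\[
\sup_{t\le T}|X(t)^z|_-\preceq\log(2+|z|),\qquad |X^2(t)^z|_-\preceq\log^2(2+|z|).
\]
We now apply \eqref{lattice}. We use Lemma \ref{lem_gauss}(iv) and \eqref{sqdiff} for $|z|\le L/8$, and the logarithmic bounds for $|z|>L/8$. This gives \eqref{momX} and $\|X_L^2-X^2\|_{T,3/4}\preceq L^{-1/2}$.

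By \eqref{boost}, $u_L^2(t)$ is the translate by $m_Lt$ of $m_L^2+2m_Lu_L^\circ(t)+u_L^\circ(t)^2$. This translation multiplies $\|\cdot\|_{-,a}$ by at most $C\la m_LT\ra^a$. Since $u_L^\circ(t)$ has law $\mu_L$, Lemma \ref{lem_gauss} and \eqref{lattice} give $\|u_L^2\|_{T,a}\preceq(\log L)^2$. The bound on $v_L$ follows from \eqref{vL} and \eqref{duh}.

Mollification now gives $u_L^2=X_L^2+2X_Lv_L+v_L^2$, which identifies the residual. Finally,
\[
\|Y_Lv_L\|_{T,3/4}\le C\sup_{t\le T}\|Y_L\|_{-,1/4}\|v_L\|_{+,1/2}\preceq L^{-1/5}(\log L)^2,
\]
which completes the proof of \eqref{momv}.
\end{proof}

\section{Localized stability}\label{s4}

This section is deterministic, and the constants $C$ are absolute. Let $v,\tilde v$ be remainders on $[0,T]$ with residuals $F,\tilde F$. Set
\[
w=\tilde v-v,\qquad U=X+v+\tfrac12w,\qquad G=\tilde F-F,\qquad
\cE(r,t)=\sup_{|z|\le r}|w(t)^z|_+ .
\]
Then $w$ is divergence free, $w(0)=0$, and
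\begin{equation}\label{eqw}
\partial_tw=\Delta w-\cB(2Uw+G).
\end{equation}
Let $R$ be large and $h=R^{1/2}$. Our first assumption is a rough polynomial bound.

\smallskip
\noindent{\bf Condition (A$_R$)} {\it The norms $\|X(t)\|_{-,\delta}$, $\|v(t)\|_{+,\delta}$ and $\|\tilde v(t)\|_{+,\delta}$ are at most $R^\delta$ for $t\le T$. The norms $\|F\|_{T,3/4}$ and $\|\tilde F\|_{T,3/4}$ are at most $R^{-1}$.}
\smallskip

Under this condition, \eqref{scale+} and \eqref{scale-} give, for $|z|\le2R$, $p\in\RR^2$ and $N\ge1$,
\begin{equation}\label{rough}
|w(t)^{z+p/N,N}|_+\le CR^{2\delta}\la p\ra^\delta,\qquad
\|U(t)^{z,N}\|_{-,\delta}\le CN^{1/8}R^{2\delta}.
\end{equation}

\subsection{Intermediate result}
The next lemma shows that the error grows at rate at most $CN^2$ if the oscillation of $U$ at scale $1/N$ is of order $N$. The size of $U$ itself does not enter the rate.

\begin{lemma}\label{lem_lin}
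There is an absolute constant $C_0\ge1$ such that the following holds for $R$ large enough. Assume {\bf (A$_R$)}. Let $N\ge1$, $0\le r\le R-2h$ and $[t_0,t_1]\subset[0,T]$. Suppose that
\begin{equation}\label{hypA}
N^2\int_{t_0}^{t_1}(A(t)-2)_+^4\,dt\le1,\qquad\mbox{where }\
A(t)=\frac1N\sup_{|z|\le r+2h}[U(t)]_{z,N}.
\end{equation}
Then, for $t\in[t_0,t_1]$,
\begin{equation}\label{gron}
\cE(r,t)\le C_0N^{1/4}e^{C_0N^2(t-t_0)}\big(\cE(r+2h,t_0)+R^{-1/5}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta:\RR^2\to[0,1]$ be $h^{-1}$-Lipschitz, equal to $1$ on $B_{r+1}$ and to $0$ outside $B_{r+1+h}$. Set
\[
D(t)=\sup_z\theta(z)\,|w(t)^{z,N}|_+ .
\]
This function is bounded. By \eqref{scale+},
\begin{equation}\label{DE}
D(t_0)\le\cE(r+2h,t_0),\qquad \cE(r,t)\le CN^{1/4}D(t).
\end{equation}
Let $\tau\in(0,1]$. Fix $t_0\le s_0\le t\le t_1$ with $t-s_0\le\tau N^{-2}$, and fix $z$ with $\theta(z)>0$.

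\smallskip
\noindent{\bf Part 1: The moving frame.}
The field $b(s,y)=(U(s)^{y,N},\chi)$ is measurable in $s$, and locally Lipschitz in $y$ uniformly in $s$. By \eqref{rough}, $|b|\le CN^{1/8}R^{2\delta}$ on $B_{2R}$. Let $y(s)$, $s\in[s_0,t]$, solve $\dot y=b(s,y)$ with $y(t)=z$. Then
\begin{equation}\label{path}
|y(s)-z|\le CR^{2\delta},\qquad\mbox{and hence}\quad|y(s)|\le r+2h\le R.
\end{equation}
For $f=w,U,G$, write $\hat f(s)=f(s)^{y(s),N}$. By \eqref{eqw} and Lemma \ref{lem_spaces}(iii),
\[
\partial_s\hat w=N^2\Delta\hat w-N\cB\big(2(\hat U-\dot y)\hat w+\hat G\big).
\]
By the choice of $y$, we have $\|\hat U(s)-\dot y(s)\|_{-,1/4}=[U(s)]_{y(s),N}\le NA(s)$. Duhamel's formula and Lemma \ref{lem_spaces}, used with the weights $1/2$ and $3/4=1/4+1/2$, yield
\begin{align}
|w(t)^{z,N}|_+\le\;&C\|\hat w(s_0)\|_{+,1/2}\nonumber\\
&+CN\int_{s_0}^t\big(N^2(t-s)\big)^{-\frac{11}{16}}
\Big(NA(s)\|\hat w(s)\|_{+,1/2}+\|\hat G(s)\|_{-,3/4}\Big)ds.\label{volt}
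\end{align}

\noindent{\bf Part 2: Contribution of distant points.}
For $p\in\RR^2$, \eqref{path} implies
\[
\theta(z)\le\theta\big(y(s)+p/N\big)+\min\Big(1,\frac{|p|+CR^{2\delta}}h\Big).
\]
Multiply this by $\la p\ra^{-1/2}|w(s)^{y(s)+p/N,N}|_+$, and use \eqref{rough} in the last term. Since
\[
\sup_p\,\la p\ra^{\delta-1/2}\min\Big(1,\frac{|p|+CR^{2\delta}}h\Big)\le Ch^{\delta-1/2},
\]
we obtain, for large $R$,
\begin{equation}\label{far}
\theta(z)\|\hat w(s)\|_{+,1/2}\le D(s)+CR^{5\delta/2-1/4}\le D(s)+R^{-1/5}.
\end{equation}

\noindent{\bf Part 3: Gronwall's argument.}
The $L^{4/3}(s_0,t)$ norm of $s\mapsto(N^2(t-s))^{-11/16}$ is at most $C\tau^{1/16}N^{-3/2}$. By \eqref{hypA}, $\|A\|_{L^4(s_0,t)}\le3N^{-1/2}$. By \eqref{scale-} and {\bf (A$_R$)}, the $L^4(s_0,t)$ norm of $\|\hat G\|_{-,3/4}$ is at most $CN^{1/8}R^{-1/4}$.

Multiply \eqref{volt} by $\theta(z)$, use \eqref{far} and H\"older's inequality, and take the supremum over $z$. This gives
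\[
D(t)\le C\big(D(s_0)+R^{-1/5}\big)+C\tau^{1/16}\sup_{[s_0,t]}D .
\]
Choose the absolute constant $\tau$ so that $C\tau^{1/16}\le1/2$. On any interval of length $\tau N^{-2}$, the quantity $D+R^{-1/5}$ is then multiplied by at most an absolute constant. Iterating and using \eqref{DE}, we obtain \eqref{gron}.
\end{proof}

\subsection{Propagation of a small error}
Set
\begin{equation}\label{param}
\Lambda=\max(1,16/\alpha_0),\qquad N_R=(\Lambda\log R)^{1/2},\qquad t_*=\frac1{20C_0\Lambda}.
\end{equation}
Our second assumption involves only one of the two remainders.

\smallskip
\noindent{\bf Condition (G$_R$)}
\[
N_R^2\int_0^T\Big(\frac1{N_R}\sup_{|z|\le R}[X(t)+v(t)]_{z,N_R}-1\Big)_+^4dt\le1.
\]

\begin{prop}\label{prop_block}
Let $R$ be large enough, and assume {\bf (A$_R$)} and {\bf (G$_R$)}. If $\cE(R,t_0)\le R^{-1/5}$, then
\[
\cE(R/2,t)\le R^{-1/10}\qquad\mbox{for }t_0\le t\le\min(t_0+t_*,T).
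\]
\end{prop}

\begin{proof}
Let $t_k=\min(t_0+kR^{-6\delta},t_0+t_*,T)$ and $r_k=R-5kh$. The final time is reached for some $k\le R^{6\delta}+1$, and $r_k\ge R/2$ for all such $k$. We prove by induction that
\begin{equation}\label{ind}
\cE(r_k,t)\le R^{-1/10}\qquad\mbox{for }t\in[t_0,t_k].
\end{equation}
This holds for $k=0$. Assume that it holds for $k$.

First take $N=R^{3\delta}$. By \eqref{rough} and \eqref{scale-}, $[U]_{z,N}\le CN^{1/8}R^{2\delta}\le N$ for $|z|\le R$. Thus \eqref{hypA} holds on $[t_k,t_{k+1}]$, whose length is at most $N^{-2}$. On this interval, Lemma \ref{lem_lin} gives
\[
\cE(r_k-2h,t)\le CR^{3\delta/4-1/10}\le1 .
\]
Together with \eqref{ind}, this shows that $\cE(r_{k+1}+3h,t)\le1$ on the whole of $[t_0,t_{k+1}]$.

Next take $N=N_R$. Let $|z|\le r_{k+1}+2h$ and $t\in[t_0,t_{k+1}]$. We use the bound just proved for $|p|\le h$, and \eqref{rough} for $|p|>h$. This yields
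\[
[w(t)]_{z,N}\le C\sup_p\la p\ra^{-1/4}|w(t)^{z+p/N,N}|_+
\le C\big(1+R^{2\delta}h^{\delta-1/4}\big)\le N .
\]
Since $U=X+v+w/2$, condition {\bf (G$_R$)} implies \eqref{hypA} on $[t_0,t_{k+1}]$ with $r=r_{k+1}$. By \eqref{param}, $e^{C_0N_R^2t_*}=R^{1/20}$. Lemma \ref{lem_lin}, now started from $t_0$, gives
\[
\cE(r_{k+1},t)\le2C_0N_R^{1/4}R^{1/20-1/5}\le R^{-1/10}\qquad\mbox{on }[t_0,t_{k+1}].
\]
This is \eqref{ind} for $k+1$.
\end{proof}

\section{Convergence in probability}\label{s5}

Fix $T>0$, and set
\begin{equation}\label{radii}
J=\lceil T/t_*\rceil,\qquad R_j=L^{2^{-j}/8},\qquad
\beta_0=2^{-J}/8,\qquad\rho_L=R_J=L^{\beta_0}.
\end{equation}
Let $\Omega_L$ be the set on which {\bf (G$_{R_j}$)} holds with $v=v_L$ for $0\le j<J$, and
\begin{equation}\label{OmL}
\sup_{t\le T}\big(\|X(t)\|_{-,\delta}+\|v_L(t)\|_{+,\delta}\big)\le\tfrac12\rho_L^\delta,\qquad
\|F_L\|_{T,3/4}\le L^{-1/8}.
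\end{equation}

\begin{prop}\label{prop_loc}
For $L$ large enough, depending on $T$, the following hold.

(i) $\PP(\Omega_L^c)\le C(T,c)\rho_L^{-1}$.

(ii) On $\Omega_L$, let $\tilde v$ be any remainder on $[0,T]$, with residual $\tilde F$, such that
\[
\sup_{t\le T}\|\tilde v(t)\|_{+,\delta}\le\rho_L^\delta,\qquad\|\tilde F\|_{T,3/4}\le L^{-1/8}.
\]
Then
\begin{equation}\label{locerr}
\sup_{t\le T}\,\sup_{|z|\le\rho_L}\big|(\tilde v-v_L)(t)^z\big|_+\le\rho_L^{-1/5}.
\end{equation}
\end{prop}

\begin{proof}
(i) We use Proposition \ref{prop_mom}, Lemma \ref{lem_gauss}(iii) and Markov's inequality with a large exponent. Outside a set of probability $C\rho_L^{-1}$, they give \eqref{OmL} as well as
\[
\sup_{t\le T}\|Y_L(t)\|_{-,1/4}\le L^{-1/8},\qquad T|m_L|\le\rho_L .
\]
Assume these bounds. Fix $j<J$, and let $N=N_{R_j}$. For $|z|\le R_j$, \eqref{scale-} gives
\[
[Y_L]_{z,N}\le CN^{1/8}L^{1/32-1/8}\le N/2 .
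\]
Recall that $X+v_L=u_L-Y_L$. The seminorm \eqref{osc} vanishes on constants, so \eqref{boost} implies
\[
\sup_{|z|\le R_j}[X(t)+v_L(t)]_{z,N}\le Z(t)+\frac N2,\qquad\mbox{where }\
Z(t)=\sup_{|z|\le2R_j}[u_L^\circ(t)]_{z,N}.
\]
Hence {\bf (G$_{R_j}$)} holds as soon as $I_j:=N^2\int_0^T(Z(t)/N-\frac12)_+^4dt\le1$.

For $x\ge0$ we have $(x/N-\frac12)_+^4\le Ce^{\alpha_0(x^2-N^2/4)}$. Moreover, $u^\circ_L(t)$ has law $\mu_L$ for every $t$. Therefore \eqref{expmom} and \eqref{param} yield
\[
\PP(I_j>1)\le\EE(I_j)\le CTN^4R_j^{2-\alpha_0\Lambda/4}\le CTN^4R_j^{-2}\le CT\rho_L^{-1}.
\]
Summing over $j<J$ proves (i).

(ii) For $v=v_L$, conditions {\bf (A$_{R_j}$)} and {\bf (G$_{R_j}$)} hold for all $j<J$. Furthermore $\cE(R_0,0)=0$, $R_{j+1}\le R_j/2$ and $R_j^{-1/10}=R_{j+1}^{-1/5}$. Apply Proposition \ref{prop_block} successively with $R=R_j$ and $t_0=jt_*$. We obtain
\[
\cE(R_{j+1},t)\le R_{j+1}^{-1/5}\qquad\mbox{for }jt_*\le t\le\min((j+1)t_*,T),
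\]
which implies \eqref{locerr}.
\end{proof}

\section{Convergence in $L^p(\Omega)$ and well-posedness}\label{s6}

\subsection{Strong convergence of the periodic solutions}

\begin{theorem}\label{th_conv}
Let $c\in\RR^2$. There is an adapted process $u=X+v$ on $[0,\infty)$ with the following property. Let $T>0$, $a\in(0,1)$, $p\in[1,\infty)$ and
\[
0<\beta<\beta_0\min\Big(\frac15,\frac a2,\frac1{2p}\Big),
\]
where $\beta_0$ is defined in \eqref{radii}. Then $\sup_{t\le T}\|v(t)\|_{+,a}\in L^p(\Omega)$, and for $L\ge L_0$,
\begin{equation}\label{rate}
\Big\{\EE\sup_{t\le T}\Big(\|u_L(t)-u(t)\|_{-,a}^p+\|v_L(t)-v(t)\|_{+,a}^p\Big)\Big\}^{1/p}\le CL^{-\beta}.
\end{equation}
\end{theorem}

\begin{remark}
For general $\nu$ and $\sigma$, one has to replace $T$ by $\sigma^2T/\nu$ in $\beta_0$. As in \cite{BM}, the exponent increases with the viscosity and decreases with the strength of the noise and with $T$. We do not claim that it is optimal.
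\end{remark}

\begin{proof}
Let $L$ be large and $L\le L'\le2L$. Set $w=v_{L'}-v_L$ and $Z=\sup_{t\le T}\|w(t)\|_{+,a/2}$. By \eqref{momv}, $Z\preceq(\log L)^2$.

On $\Omega_L\cap\Omega_{L'}$, Proposition \ref{prop_loc}(ii) applies to $\tilde v=v_{L'}$, because $\frac12\rho_{L'}^\delta\le\rho_L^\delta$. Separating $|z|\le\rho_L$ from $|z|>\rho_L$, we deduce that on $\Omega$,
\[
\sup_{t\le T}\|w(t)\|_{+,a}\le\rho_L^{-1/5}+\rho_L^{-a/2}Z+Z\,1_{\Omega_L^c\cup\Omega_{L'}^c}.
\]
By H\"older's inequality and Proposition \ref{prop_loc}(i), the $L^p(\Omega)$ norm of the right hand side is at most
\[
C(\log L)^2\big(\rho_L^{-1/5}+\rho_L^{-a/2}+\rho_L^{-1/(2p)}\big)\le CL^{-\beta}.
\]
Summing over dyadic scales shows that $v_L$ converges, at this speed, to an adapted continuous function $v$. The limit does not depend on $T$, $a$ or $p$. Since $u_L-u=Y_L+v_L-v$, \eqref{momX} completes the proof of \eqref{rate}. Bounded values of $L$ are covered by Proposition \ref{prop_mom}.
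\end{proof}

\subsection{Existence and uniqueness}

\begin{theorem}\label{th_wp}
Let $c\in\RR^2$. Outside a null set, the following holds for every $T>0$. The process $u$ of Theorem \ref{th_conv} is a solution of \eqref{NS} on $[0,T]$ with $u(0)=u_0+c$, and every solution on $[0,T]$ in the sense of Definition \ref{def_sol} coincides with it.
\end{theorem}

\begin{remark}
The competing solution need not be adapted or stationary, and the null set does not depend on it. By Fubini's theorem, the conclusion holds almost surely for almost every fixed realization of $u_0$.
\end{remark}

\begin{proof}
By \eqref{rate} and \eqref{momv}, almost surely along $L=2^n$ we have, for every $T$,
\[
\sup_{t\le T}\|v_L(t)-v(t)\|_{+,\delta}\to0,\qquad\|F_L\|_{T,3/4}\to0.
\]
By Lemma \ref{lem_spaces}(i) and \eqref{duh}, we may pass to the limit in \eqref{mild}. Thus $v$ is a remainder with residual $0$.

Let $T$ be rational. By Proposition \ref{prop_loc}(i) and the Borel-Cantelli lemma, almost every realization belongs to $\Omega_{2^n}$ for all large $n$. Fix such a realization, and let $X+\tilde v$ be a solution on $[0,T]$. Since $\sup_{t\le T}\|\tilde v(t)\|_{+,\delta}$ is finite, it is smaller than $\rho_{2^n}^\delta$ for large $n$. Then \eqref{locerr} shows that $v_{2^n}\to\tilde v$ locally uniformly, so that $\tilde v=v$. Arbitrary $T$ follows by continuity in time.
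\end{proof}

\subsection{Invariance of the enstrophy measure}
In this subsection, the superscript in $u^c$ and $u_L^c$ indicates the value of the parameter $c$. Define a $\sigma$-finite measure on tempered distributions by
\[
{\mathfrak m}(\Gamma)=\int_{\RR^2}\PP(u_0+c\in\Gamma)\,dc .
\]
Under ${\mathfrak m}$, the vorticity is a white noise and $(u,\chi)$ is distributed according to Lebesgue measure. This last factor reflects Galilean invariance.

\begin{theorem}\label{th_inv}
For every $t\ge0$ and every Borel set $\Gamma$,
\[
\int_{\RR^2}\PP(u^c(t)\in\Gamma)\,dc={\mathfrak m}(\Gamma).
\]
\end{theorem}

\begin{proof}
Let $f(u)=\Phi((u,\chi),(u,\psi_1),\dots,(u,\psi_n))$, where $\Phi$ is continuous with compact support and the $\psi_i$ are test functions. The law of the process $u_L^\circ$ does not depend on $c$. We use \eqref{boost}, the change of variables $m=c-(u_L^\circ(0),\chi)$, and the fact that $u_L^\circ(t,\cdot-mt)$ has law $\mu_L$ for fixed $m$. This gives
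\begin{equation}\label{invL}
\int\EE f(u_L^c(t))\,dc=\int\EE f\big(m+u_L^\circ(t,\cdot-mt)\big)\,dm
=\int\EE f(m+g_L)\,dm .
\end{equation}
Thus the left hand side does not depend on $t$.

By \eqref{boost} again, $u_L^c(t)$ has the law of $c+u_L^0(t,\cdot-ct)$. Letting $L\to\infty$, the same relation holds for $u^c(t)$, whose law is therefore measurable in $c$. If $f(c+u_L^0(t,\cdot-ct))\ne0$, then
\[
|c|\le C+C\la c\ra^\delta\|u_L^0(t)\|_{-,\delta}.
\]
By Theorem \ref{th_conv}, the fourth moment of $\|u_L^0(t)\|_{-,\delta}$ is bounded uniformly in $L$. Hence $|\EE f(u^c_L(t))|\le C\la c\ra^{-4(1-\delta)}$, which is integrable on $\RR^2$. Dominated convergence in \eqref{invL}, at times $t$ and $0$, yields
\[
\int\EE f(u^c(t))\,dc=\int\EE f(u_0+c)\,dc .
\]
The same bound shows that both measures are finite on the sets $\{|(u,\chi)|\le r\}$. They are therefore determined by the functions $f$.
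\end{proof}

\section{Appendix}

In this section we prove Lemma \ref{lem_gauss}. We use hypercontractivity and Kolmogorov's criterion for distributions (see \cite{CW,FM}) in the following form. Let $f$ belong to a fixed Wiener chaos, and suppose that
\begin{equation}\label{kolm}
\EE|(f,\varphi^r_x)|^2\le b^2r^{-1/8}
\end{equation}
for $\varphi\in\cT$, $r\le1$ and $x$ in a fixed large ball. Then $|f|_-\preceq b$. Suppose moreover that $f$ depends on $t\in[0,T]$, and that $f(t)-f(s)$ satisfies \eqref{kolm} with the extra factor $|t-s|^{1/16}$. Then $f$ has a continuous version, and $\sup_{t\le T}|f(t)|_-\preceq b$.

If $g$ has law $\mu_L$ and $\psi$ is a test function, then
\begin{equation}\label{var}
\EE|(g,\psi)|^2\le\frac1{L^2}\sum_{k\in\frac{2\pi}L{\mathbb Z}^2\setminus\{0\}}\frac{|\hat\psi(k)|^2}{|k|^2}.
\end{equation}

\subsection{Moments of the periodic fields}
We prove (i) and (iii). For $\psi=\varphi_x^r$, we have $|\hat\psi(k)|\le C\min(1,(r|k|)^{-1})$. The right hand side of \eqref{var} is then at most $C\log(2L/r)$. This gives the bounds on $g$ and $m_L$.

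For $X_L(t)-X_L(s)$, the summand in \eqref{var} is multiplied by
\[
2\big(1-e^{-|t-s||k|^2}\big)\le2|t-s|^{1/16}|k|^{1/8}.
\]
The sum is then at most $C|t-s|^{1/16}r^{-1/8}$, and (iii) follows.

The law $\mu_L$ is invariant under translations and under $g\mapsto i^{-1}g(i\,\cdot)$. Hence $\EE(\chi^r_0*g)^2=0$, so that $(\chi_0^r*g)^2$ belongs to the second chaos. The covariances of the components of $g$ are bounded by $C\log(2L/d(x,y))$, where $d$ is the periodic distance. This kernel belongs to every $L^q$ with $q<\infty$. By Wick's formula, $(\chi_0^r*g)^2$ converges in $L^2(\Omega;H^{-2}_{per})$, and
\[
\EE|(g^2,\varphi_x^r)|^2\le C\log^2(2L/r).
\]
Then \eqref{kolm} gives (i).

\subsection{Exponential moments}
We prove (ii). The field $g^{z,N}$ has law $\mu_{NL}$, so we first bound $[g]_{0,1}$ uniformly in $L$. The function $\psi=\varphi_x^r-\chi\int\varphi$ has mean zero, and
\[
|\hat\psi(k)|\le C\min\big(\la x\ra|k|,\,1,\,(r|k|)^{-1}\big).
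\]
By \eqref{var}, $\EE|(g-(g,\chi),\varphi^r_x)|^2\le C\log(2\la x\ra/r)$, with $C$ independent of $L$. Then \eqref{kolm} and \eqref{lattice} give $\EE[g]_{0,1}\le C$. Since $[\,\cdot\,]_{0,1}$ is a seminorm, Fernique's theorem provides absolute constants $\alpha>0$ and $C$ such that
\[
\EE\exp\big(\alpha[g]_{z,N}^2\big)\le C\qquad\mbox{for all }z,\ N\mbox{ and }L.
\]
If $|z-z'|\le1/N$, then $g^{z,N}$ is a translate of $g^{z',N}$ by a vector of length at most $1$. Hence $[g]_{z,N}\le C[g]_{z',N}$. Covering $B_R$ by $C(NR)^2$ balls of radius $1/N$ yields \eqref{expmom}.

\subsection{Comparison of the linear solutions}
We prove (iv). Set
\[
H_0=g_L+m_L-u_0-c,\qquad H_1(t)=\sqrt2\big(\bP_LW_L(t)-\bP W(t)\big),\qquad H=H_0+H_1 .
\]
In $Q_L$, both $H_0$ and $H_1(t)$ are divergence free with constant curl, hence harmonic. For $|x|\le L/4$, their derivatives at $x$ are obtained by testing against derivatives of $\chi_x^{L/8}$, whose $L^2$ norm is $C/L$.

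For $\psi$ supported in $Q_L$, the process $(H_1(t),\psi)$ is a Brownian motion with variance at most $Ct\|\psi\|_{L^2}^2$. The variable $(H_0,\partial_i\psi)$ is centered Gaussian with variance at most $C\|\psi\|_{L^2}^2$. Therefore, for $|x|\le L/4$,
\[
\sup_{t\le T}|\nabla^nH_1(t,x)|\preceq L^{-1-n}\quad(n\ge0),\qquad
|\nabla^nH_0(x)|\preceq L^{-n}\quad(n\ge1).
\]
Furthermore, $H_0(0)=(H_0,\chi)=0$, so that $|H_0(x)|\preceq|x|/L$. The Sobolev embedding on unit balls gives
\[
\sup_{t\le T}|H(t)^z|_+\preceq\la z\ra/L\qquad\mbox{for }|z|\le L/5 .
\]
Since $dY_L=\Delta Y_L\,dt+dH$ and $Y_L(0)=H(0)$, we have
\[
Y_L(t)=H(t)+\int_0^te^{(t-s)\Delta}\Delta H(s)\,ds .
\]
The distribution $\Delta H(s)$ vanishes in $Q_L$. It is a combination of derivatives of order at most two of white noises, so its $H^{-4}$ norm on any unit ball is $\preceq1$. For $t\le T$ and $|x|\ge1$, the heat kernel and its derivatives are $O(e^{-|x|^2/8T})$. Summing over unit balls, we find that the $C^1(B_{L/4})$ norm of the last integral is $\preceq L^{-1}$, uniformly in $t\le T$. This proves (iv). \qed

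\end{document}
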